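# Classification of wave breaking and genericity of the $C^{1/3}$ cusp for the generalized Fornberg–Whitham and Burgers–Hilbert equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Saut and Wang constructed solutions of the generalized Fornberg–Whitham equation of order $\alpha<0$ that form a single self-similar $C^{1/3}$ cusp. Their data are very steep and already close to the Burgers profile. We prove that this behaviour occurs for an open and dense subset of all data in $H^s$, $s>7/2$, whose solutions blow up. For arbitrary smooth data we classify the singular points: each is either asymptotic to one of the self-similar Burgers solutions, with an explicit rate, or infinitely degenerate. The results hold for all $\alpha\le0$, for the Burgers–Hilbert equation, and for every Mikhlin multiplier source.

## 1. Introduction

We study real solutions of
$$u_t+uu_x=Ku,\qquad x\in\mathbb R,\qquad u(0)=u_0,\tag{1}$$
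where $K$ is a Fourier multiplier whose symbol $m\in C^\infty(\mathbb R\setminus\{0\})$ satisfies
$$m(-\xi)=\overline{m(\xi)},\qquad |m^{(j)}(\xi)|\le \mathsf c_j|\xi|^{-j}\quad(j\ge0).\tag{2}$$
The generalized Fornberg–Whitham equation has $m=i\xi(1+\xi^2)^{(\alpha-1)/2}$, which satisfies (2) for every $\alpha\le0$. The Fornberg–Whitham equation is the case $\alpha=-1$. The Burgers–Hilbert equation has $m=-i\operatorname{sgn}\xi$.

### 1.1. Previous results

Saut and Wang [SW, Theorem 2.1] treat $\alpha<0$. They take $H^5$ data with very large slope which, after rescaling, are close to the ground-state Burgers profile. They show that the solution stays bounded, that $\frac1{3(T-t)}\le\|u_x\|_\infty\le\frac3{T-t}$, and that a $C^{1/3}$ cusp forms at one point. The rescaled solution converges locally to a Burgers profile, with no stated rate.

Yang constructed stable [Y1] and unstable [Y2] self-similar breaking for Burgers–Hilbert. Oh and Pasqualotto [OP, Theorem 1.1] treat dispersive and dissipative multipliers of order less than $2k/(2k+1)$. They construct solutions with data in $H^{2k+3}$ that stay bounded in $C^{1/(2k+1)}$ and blow up in every higher Hölder norm; for $k=1$ this is stable in $H^5$. Kim, Kwon and Shim [KKS] obtain stable cusps for a class extending the $b$-family, which contains the Fornberg–Whitham equation. All these results concern prepared data.

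For larger classes of data there are breaking criteria and information on the lifespan and the blow-up rate [CE, I, SSWZ, BNR]. These do not describe the singularity.

For the Burgers equation itself, classification and genericity follow from the explicit solution formula [S, CGM]. Genericity is also known for local balance laws [BN], and for equations such as the variational wave and Camassa–Holm equations, which become regular semilinear systems in characteristic variables [BC, LZ]. I know of no classification or genericity theorem for the nonlocal equations (1).

### 1.2. New results

Fix $s>7/2$ and write $H^\infty=\bigcap_rH^r$. Let $T=T(u_0)$ be the lifespan, and put
$$\mathcal B^s=\{u_0\in H^s:T<\infty\},\qquad \tau=T-t,\qquad L=L(\tau)=\log(e+1/\tau).$$
Define the flow by $X_t=u(t,X)$, $X(0,a)=a$, and set
$$U=u(t,X),\qquad J=X_a,\qquad W=U_a.$$
For an integer $k\ge1$ and $\nu>0$, let $B=B_{k,\nu}(\tau,y)$ be the real root of
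$$y=-\tau B-\nu B^{2k+1}.$$
This is the $k$-th self-similar Burgers solution: $B(\tau,y)=\tau^{1/2k}B(1,y/\tau^{1+1/2k})$. The profiles in [SW] are those with $k=1$.

**Theorem A (classification).** *Let $u_0\in\mathcal B^s$.*

**(a)** *The solution is bounded, and for $t$ near $T$*
$$\|u_x(t)\|_\infty=-\min u_x(t)=\frac1\tau+O(L).$$
*The functions $X,U,J,W$ converge uniformly as $t\uparrow T$. Put $J_*=J(T,\cdot)$. The set $S=\{J_*=0\}$ is compact and nonempty, and $W(T,\cdot)<0$ on $S$. The slope is unbounded near $(T,x)$ if $x\in X(T,S)$. At every other point $(T,x)$, both $u$ and $u_x$ extend continuously.*

*Say that $a_*\in S$ has* **type $k$** *if $J_*(a_*+r)/r^{2k}$ has a finite positive limit as $r\to0$. Say that it has* **type $\infty$** *if $J_*(a_*+r)=O(|r|^p)$ for all $p$.*

**(b)** *If $u_0\in H^\infty$, every point of $S$ has a type in $\{1,2,\dots,\infty\}$.*

**(c)** *Let $a_*$ have type $k<\infty$. Put $\bar x(t)=X(t,a_*)$, $\bar u(t)=U(t,a_*)$ and $y=x-\bar x(t)$. There is $\nu>0$ such that*
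$$u(t,x)-\bar u(t)=(1+\varepsilon_0)B_{k,\nu}(\tau,y),\qquad u_x(t,x)=(1+\varepsilon_1)\partial_yB_{k,\nu}(\tau,y),\tag{3}$$
*where $\varepsilon_0,\varepsilon_1\to0$ as $(t,x)\to(T,\bar x(T))$ with $t\le T$. If $s>2k+\frac52$, then*
$$|\varepsilon_0|+|\varepsilon_1|\le C\big(\tau L+|y|^{1/(2k+1)}\big).\tag{4}$$

**(d)** *If all points of $S$ have finite type, then $S$ is finite. If $k$ is the largest type, $u(t)$ is bounded in $C^{1/(2k+1)}(\mathbb R)$ and in no higher Hölder space. If some point has type $\infty$, then $u(t)$ is bounded in no $C^\gamma$ with $\gamma>0$.*

Formula (3) holds in a full backward neighbourhood of the singular point. At $t=T$ it gives the exact cusp $u-\bar u\sim-(y/\nu)^{1/(2k+1)}$. In self-similar variables, (4) gives $C^1_{\rm loc}$ convergence at the rate $\tau^{1/2k}$.

Let $\mathcal G^s\subset\mathcal B^s$ be the set of data for which $S$ is a single point of type 1. By Theorem A, these solutions break in the way described in [SW].

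**Theorem B (genericity).** *The set $\mathcal B^s$ is open in $H^s$, and $\mathcal G^s$ is open and dense in $\mathcal B^s$. Moreover, through each $u_0\in\mathcal B^s\cap H^\infty$ passes a smooth curve $(u_0^\lambda)_{|\lambda|<\lambda_0}$ in $H^\infty$, with $u_0^0=u_0$, such that $\{\lambda:u_0^\lambda\notin\mathcal G^s\}$ has Hausdorff dimension at most $1/3$.*

**Corollary C (explicit data).** *Let $f\in H^s$, and suppose $f'$ attains its minimum at a single point $a_0$, with $f'''(a_0)>0$. There are $\Lambda>0$ and an $H^s$ neighbourhood $\mathcal V$ of $f$ such that $A\tilde f(\cdot/d)\in\mathcal G^s$ whenever $\tilde f\in\mathcal V$, $A,d>0$ and $A/d\ge\Lambda$.*

The main new statements are Theorem B and the fact that Theorem A requires no hypothesis on the size or shape of the data. We make no claim for operators of positive order.

### 1.3. Method

For singular kernels, no regular continuation of the Lagrangian system through time $T$ is at hand, so we do not use transversality. Instead we measure derivatives of $J$ and $W$ relative to $J$ itself. In these norms the nonlocal term costs only a logarithm, however degenerate the flow is. For density, we show that a degenerate or multiple singularity makes the lifespan infinitely concave along a suitable curve of data. This can happen only on a small set of parameters.

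Several ingredients are classical. Section 2 combines a logarithmic inequality of Beale–Kato–Majda type with the extremal-slope argument of Seliger and of [CE]. Lemma 3 uses the difference-quotient structure familiar from Calderón commutators, and Lemma 4 uses a variant of Glaeser's inequality. Reading a cusp from the vanishing of $J$ is standard; see [NRSV, KK]. The inverse slope is also used in [KK].

## 2. The blow-up rate

Since $K$ is bounded on every $H^r$, the standard local theory for the Burgers equation [K, KP] applies to (1) in both time directions. We use the following facts, for $r>3/2$.

* There is a unique maximal solution in $C_tH^r$, and
$$\|u(t)\|_{H^r}\le\|u(t')\|_{H^r}\exp\Big(C_r\Big|\int_{t'}^tN\Big|\Big),\qquad N:=1+\|u_x\|_\infty.\tag{5}$$
The lifespan does not depend on $r$, and $T<\infty$ forces $\int_0^TN=\infty$.
* On a compact interval of existence, nearby solutions exist and depend continuously on the data in $H^r$. A smooth curve of $H^\infty$ data gives a smooth curve of solutions.

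Put $v=u_x(t,X)=W/J$ and $q=(Ku_x)(t,X)$. Then
$$J_t=W,\qquad W_t=qJ,\qquad v_t=-v^2+q.\tag{6}$$
Fix an even $\varphi\in C_c^\infty(-2,2)$ equal to 1 on $[-1,1]$. For a Schwartz function $\Gamma$, put
$$[\Gamma]_n=\sum_{j\le n}\int|y|^j|\Gamma^{(j)}(y)|\,dy.$$

**Lemma 1.** *For $\epsilon=2^{-i}$, $i\ge1$, one can write $Kf=\Gamma_\epsilon*f+R_\epsilon f$ with $\Gamma_\epsilon$ Schwartz and*
$$[\Gamma_\epsilon]_n\le C_n\log\frac1\epsilon,\qquad|\Gamma_\epsilon(y)|\le\frac C{|y|},\qquad\|\partial_x^nR_\epsilon f\|_\infty\le C_{n,\sigma}\,\epsilon^\sigma\|f\|_{H^{n+1/2+\sigma}}$$
*for $n\ge0$ and $0<\sigma\le\frac12$.*

*Proof.* Let convolution with $\Gamma_\epsilon$ have symbol $m(\xi)(\varphi(\epsilon\xi)-\varphi(\xi/\epsilon))$. A dyadic decomposition gives $\Gamma_\epsilon(y)=\sum_{-i<j\le i}2^j\kappa_j(2^jy)$, where by (2) the $\kappa_j$ form a bounded subset of the Schwartz class. This gives the first two bounds. The symbol of $R_\epsilon$ is bounded and supported where $|\xi|\le2\epsilon$ or $|\xi|\ge1/\epsilon$. Cauchy–Schwarz gives the third bound. ∎

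Taking $\epsilon\approx(2+\|f\|_{H^1})^{-2}$, we obtain
$$\|Kf\|_\infty\le C(1+\|f\|_\infty)\log(2+\|f\|_{H^1}).\tag{7}$$

**Proposition 2.** *Each $u_0\in\mathcal B^s$ has an $H^s$ neighbourhood $\mathcal U\subset\mathcal B^s$ on which $T$ is bounded and continuous. Uniformly on $\mathcal U$, with $M=-\min u_x$,*
$$N\le C/\tau,\qquad|M-1/\tau|\le CL,\qquad|q|\le CL/\tau.\tag{8}$$
*Also $\|u_x\|_\infty=M$ for $t$ near $T$.*

*Proof.* Put $P=\max u_x$ and
$$I(t)=2+\log(2+\|u_0\|_{H^2})+\int_0^tN.$$
By (5) and (7), $|q|\le C_0NI$, with $C_0$ depending only on (2). The functions $M$ and $P$ are locally Lipschitz. Evaluating (6) at extremal labels gives, almost everywhere,
$$|M'-M^2|\le C_0NI,\qquad P'\le C_0NI.$$
Let $\kappa=\max(4,4C_0)$ and consider the condition
$$M>P,\qquad N>\kappa I.\tag{9}$$
While it holds, $N=1+M>2\kappa\ge8$, and therefore
$$\tfrac12N^2\le M'=N'\le2N^2,\qquad P'\le\tfrac14N^2,\qquad\kappa I'\le\tfrac12N^2.$$
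So $M-P$ and $N-\kappa I$ are nondecreasing. Thus (9), once true, persists and forces $T<\infty$ and $N\to\infty$. Integrating $(1/N)'$ then gives $\frac1{2\tau}\le N\le\frac2\tau$.

Conversely, suppose $T<\infty$. Then $I\to\infty$, so $N/I=(\log I)'$ is unbounded. Choose $\kappa'>\max(\kappa,N(0)/I(0))$, and let $t_1$ be the first time at which $N=\kappa'I$. If $P(t_1)\ge M(t_1)$, some label satisfies $1+v\le\kappa'I$ on $[0,t_1]$ with equality at $t_1$. At that label $v_t(t_1)>0$. But (6) gives $v_t\le-(N-1)^2+N^2/4<0$, a contradiction. So (9) holds at $t_1$.

Choose $\mathcal U$ so that its solutions are uniformly bounded in $H^s$ slightly beyond $t_1$ and satisfy (9) at $t_1$. Then $\mathcal U\subset\mathcal B^s$. The lifespan is lower semicontinuous by the local theory. It is upper semicontinuous and bounded because $T\le t+2/N(t)$ for $t\ge t_1$.

Finally, $N\le C/\tau$ gives $I\le CL$, and hence the bound on $q$. For $t\ge t_1$ we have $|(1/M)'+1|\le C\tau L$. So $1/M=\tau+O(\tau^2L)$, which completes (8). ∎

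From now on, constants are uniform on $\mathcal U$ unless a particular solution has been fixed. We write $\tau'=T-t'$ and $\tau_0=T-t_0$.

By (8), $\exp\int_{t'}^tM\le C\tau'/\tau$. Since $J_t=vJ$, it follows that
$$J(t',a)\le C\frac{\tau'}\tau J(t,a)\quad(t'\le t),\qquad J\ge c\tau.\tag{10}$$
Also $\frac d{dt}\|u\|_2^2\le C\|u\|_2^2$ and
$$\frac d{dt}\|u_x\|_2^2=-\int u_x^3+2\int u_xKu_x\le(M+C)\|u_x\|_2^2.$$
Hence
$$\|u\|_{H^1}\le C\tau^{-1/2}.\tag{11}$$
In particular $|U_t|\le\|Ku\|_\infty\le C\tau^{-1/2}$. So $u$ is bounded, and $U$ and $X$ converge uniformly as $t\uparrow T$.

Call a quantity *tempered* if it is bounded by $C\tau^{-C}$. By (5) and (8), $\|u\|_{H^s}$ is tempered. Let $n<s-\frac32$ be an integer. For $1\le j\le n+1$, the expression $(\partial_t-v)\partial_a^jX$ is a polynomial in derivatives of $u$ of order at most $j$ and in lower derivatives of $X$. By induction, these $\partial_a^jX$ are tempered.

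At any given time, apply Lemma 1 with $\epsilon$ comparable to a sufficiently large power of $\min(\tau,\frac12)$. The chain rule gives
$$q=(\Gamma*u_x)\circ X+q_1,\qquad[\Gamma]_n\le CL,\qquad|\Gamma(y)|\le\frac C{|y|},\qquad|\partial_a^jq_1|\le C\quad(j\le n).\tag{12}$$
Since $s>7/2$, we may always take $n=2$.

## 3. Estimates relative to the Jacobian

In Section 6 the solution and its flow will depend on a parameter $\lambda$, so we allow this now. Write $\partial^\beta=\partial_a^{\beta_1}\partial_\lambda^{\beta_2}$, taken at fixed $t$. Set
$$E_\beta(t)=1+\sup_a\frac{|\partial^\beta J|+\tau|\partial^\beta W|}{J},\qquad\Pi_\beta=\sum_{\substack{\gamma_1+\dots+\gamma_j=\beta\\ \gamma_i\ne0}}E_{\gamma_1}\cdots E_{\gamma_j},\qquad\Pi_0=1.$$
We also write $E_a$, $E_{aa}$, $E_{a\lambda}$, and so on. By (8), $E_0\le C$.

**Lemma 3.** *For every Schwartz function $\Gamma$,*
$$\big|\partial^\beta[(\Gamma*u_x)\circ X]\big|\le C[\Gamma]_{|\beta|}\,\Pi_\beta/\tau.$$
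*If $\operatorname{supp}\Gamma\subset[-d,d]$, the bound at a label $a$ holds with the suprema restricted to labels within $Cd/\tau$ of $a$.*

*Proof.* Changing variables,
$$(\Gamma*u_x)(X(a))=\int\Gamma(D)\,W(a+z)\,dz,\qquad D=X(a)-X(a+z)=-\int_0^zJ(a+z')\,dz'.$$
Because $J>0$, we have $|\partial^\gamma D|\le E_\gamma|D|$ at fixed $z$. By (10), $|D|\ge c\tau|z|$. This justifies differentiation under the integral and gives the last assertion.

Each term of $\partial^\beta[\Gamma(D)W(a+z)]$ has the form
$$\Gamma^{(j)}(D)\,\partial^{\gamma_1}D\cdots\partial^{\gamma_j}D\;\partial^{\gamma_0}W(a+z),$$
with $\gamma_0+\dots+\gamma_j=\beta$ and $\gamma_1,\dots,\gamma_j\neq0$. It is bounded by $C\tau^{-1}\Pi_\beta\,|D|^j|\Gamma^{(j)}(D)|\,J(a+z)$. Now integrate, using $J(a+z)\,dz=|dD|$. ∎

Combine Lemma 3 with (12), and apply the Leibniz rule to $v=W/J$ and to $qJ$. For $a$-derivatives of order at most two, this gives
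$$|\partial^\beta v|\le C\frac{\Pi_\beta}\tau,\qquad|\partial^\beta q|\le CL\frac{\Pi_\beta}\tau,\qquad|\partial^\beta(qJ)|\le CLJ\frac{\Pi_\beta}\tau.\tag{13}$$
Any $C^2$ function $f(t)$ satisfies, for $t_0\le t$,
$$|f(t)|+\tau|f_t(t)|\le|f(t_0)|+\tau_0|f_t(t_0)|+\int_{t_0}^t\tau'|f_{tt}(t')|\,dt'.\tag{14}$$
Apply this to $f=\partial^\beta J$, for which $f_{tt}=\partial^\beta(qJ)$. Dividing by $J(t,a)$ and using (10), we find
$$\tau E_\beta(t)\le C\tau_0E_\beta(t_0)+C\int_{t_0}^tL(\tau')\,\tau'\,\Pi_\beta(t')\,dt'.\tag{15}$$

**Lemma 4.** $E_a\le C\tau^{-1/2}$ *and* $E_{aa}\le C\tau^{-1}$.

*Proof.* We first show $E_a^2\le CE_{aa}$. Fix $t$ and write $E=E_{aa}$. The function $\zeta=J_a/J$ satisfies $\zeta_a\le E-\zeta^2$ on $\mathbb R$. If $|\zeta|>\sqrt E$ somewhere, this Riccati inequality makes $\zeta$ blow up at a finite label. Hence $|J_a|\le\sqrt E\,J$.

It follows that $J(b)\le eJ(a)$ for $|b-a|\le E^{-1/2}$. On this interval $\tau|W|\le CJ(a)$ and $\tau|W_{aa}|\le CEJ(a)$. Taylor's formula gives $\tau|W_a(a)|\le C\sqrt E\,J(a)$, as required.

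Thus $\Pi_{aa}=E_{aa}+E_a^2\le CE_{aa}$, and (15) is a linear inequality for $\tau E_{aa}$. Since $L$ is integrable, Gronwall's lemma bounds $\tau E_{aa}$. ∎

In particular,
$$J(t,b)\asymp J(t,a)\qquad\text{for }|b-a|\le\sqrt\tau.\tag{16}$$

**Lemma 5.** $|J|+|W|\le C$ *and* $|W_t|\le C\tau^{-3/4}$.

*Proof.* Fix $(t,a)$, and put $j=J(t,a)$ and $d=cj\sqrt\tau$ with $c$ small. By (16), $|u_x|\le C\|W\|_\infty/j$ within distance $d$ of $X(t,a)$. Split the convolution in (12) at $|y|=d$. On the outer part use Cauchy–Schwarz and (11). This gives
$$|W_t|=j|q|\le CL\|W\|_\infty+Cjd^{-1/2}\tau^{-1/2}+Cj\le C\tau^{-3/4}\big(1+\|J\|_\infty+\|W\|_\infty\big).$$
Since $J_t=W$, Gronwall's lemma finishes the proof. ∎

**Proof of Theorem A(a).** Boundedness and the rate were proved in Section 2. By Lemma 5, $J$ and $W$ converge uniformly. For each $t<T$ we have $J(t,a)\to1$ as $|a|\to\infty$. The same therefore holds for $J_*$, and $S$ is compact. It is nonempty because $W/J$ is unbounded.

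On $S$, (10) gives $W(T,a)=-\lim J/\tau\le-c$, so $v\to-\infty$ there. If $x\notin X(T,S)$, then $x=X(T,a)$ for some $a$ with $J_*(a)>0$. The inverse flow is then continuous near $(T,x)$, and hence so are $u$ and $u_x$. ∎

Define $Z=J+\tau W$. Then $Z_t=\tau qJ$ and $Z\to J_*$. Lemmas 4 and 5, with (10) and (13), give
$$J\asymp J_*+\tau,\qquad|Z-J_*|\le C\tau L\,(J_*+\tau),\qquad|\partial_a^jZ_t|\le CLJ\tau^{-j/2}\quad(j\le2).\tag{17}$$

## 4. Second-order behaviour and openness

**Lemma 6.** *Let $a_*\in S$, $0\le t_0<T$ and $0<|r|\le\sqrt{\tau_0}$. For some $b$ between $a_*$ and $a_*+r$,*
$$\Big|\frac{2J_*(a_*+r)}{r^2}-Z_{aa}(t_0,b)\Big|\le C_1\tau_0L(\tau_0),$$
*with $C_1$ uniform on $\mathcal U$. Consequently $\lim_{r\to0}J_*(a_*+r)/r^2$ exists and is finite.*

*Proof.* By (16) and (17), $J\le C\tau$ in the region $|a-a_*|\le\sqrt\tau$. At $a_*$ we have $Z\to0$ and $|Z_a|\le JE_a\to0$. Integrating (17) back from $T$ gives
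$$|Z(t,a_*)|\le C\tau^2L,\qquad|Z_a(t,a_*)|\le C\tau^{3/2}L.$$
Choose $t$ with $\tau=r^2$. By (17) and Taylor's formula,
$$J_*(a_*+r)=\tfrac12Z_{aa}(t,b)\,r^2+O(r^4L).$$
The segment $[t_0,t]\times\{b\}$ lies in the region above, so $|Z_{aat}|\le CL$ on it. This proves the inequality. To obtain the limit, let $r\to0$ and then $\tau_0\to0$. ∎

**Proof that $\mathcal G^s$ is open.** Let $u_0\in\mathcal G^s$, with $S=\{a_*\}$ and $J_*(a_*+r)\sim c_*r^2$. Fix $t_0$ such that $C_1\tau_0L(\tau_0)<c_*/4$. By Lemma 6 there is $r_0>0$, with $2r_0<\sqrt{\tau_0}$, such that $Z_{aa}(t_0,\cdot)>c_*$ on $Q=[a_*-r_0,a_*+r_0]$. These strict inequalities persist for nearby data, because $T$ and the solution on $[0,t_0]$ depend continuously on the data.

Since $|J-J_*|\le C\tau$ uniformly on $\mathcal U$, the map $u_0\mapsto J_*$ is continuous into $L^\infty$. Also $\inf_{\mathbb R\setminus Q}J_*>0$. So for nearby data the nonempty set $\tilde S$ lies in $Q$. Applying Lemma 6 at any $\tilde a\in\tilde S$ gives
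$$\tilde J_*(a)\ge\tfrac38c_*(a-\tilde a)^2\qquad(a\in Q).$$
Thus $\tilde S=\{\tilde a\}$, and this point has type 1. ∎

**Proof of Corollary C.** The substitution $u(t,x)=A\tilde u(At/d,x/d)$ replaces $m$ by $(d/A)m(\xi/d)$. For $d\le A$ this symbol satisfies (2) with the same constants. It therefore suffices to consider data $f_n\to f$ in $H^s$ and symbols $m_n$ that satisfy (2) uniformly, with $\|m_n\|_\infty\to0$.

For the limiting Burgers solution $u$ we have $T=-1/f'(a_0)$ and $J_*=1+Tf'$. This function has a single zero, of type 1. The solutions $u_n$ satisfy
$$\tfrac d{dt}\|u_n-u\|_2\le C\|u_x\|_\infty\|u_n-u\|_2+\|m_n\|_\infty\|u_n\|_2.$$
Combine this with (5), interpolation and a continuity argument. On each compact subinterval of $[0,T)$, the $u_n$ exist for large $n$, are bounded in $H^s$, and converge to $u$ in $H^r$ for every $r<s$.

These properties and (2) are all that Proposition 2 and the openness proof use about nearby solutions. So for large $n$, the singular set of $u_n$ is a single point of type 1. ∎

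## 5. Classification

The next lemma gains one order in the expansion of $J_*$. It assumes no lower bound on $J_*$, so $a_*$ need not be isolated in $S$.

**Lemma 7.** *Let $p\ge2$ be an integer with $s>p+\frac52$. If $J_*(a_*+r)=O(|r|^p)$, then*
$$J_*(a_*+r)=c_pr^p+O(|r|^{p+1})$$
*for some $c_p\in\mathbb R$.*

*Proof.* Take $a_*=0$, put $n=p+1$, and consider only times with $\tau\le1$. Let
$$\rho=\tau^{1/p},\qquad\Omega_R=\{(t,a):|a|\le R\rho\}.$$
If $(t,a)\in\Omega_R$, the same is true at earlier times. By (17), $c\tau\le J\le C_R\tau$ on $\Omega_R$. For $\theta\ge1/p$ consider the statement
$$\mathrm H(\theta):\qquad|\partial_a^nJ|+\tau|\partial_a^nW|\le C_R\,\tau^{1-n\theta}\ \text{ on }\Omega_R,\text{ for every }R.$$
It holds for large $\theta$, because the left side is tempered.

Assume $\mathrm H(\theta)$. Interpolation on intervals of length $\tau^\theta\le\rho$ gives, on every $\Omega_R$,
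$$|\partial_a^jJ|+\tau|\partial_a^jW|\le C_R\,\tau^{1-j\theta}\qquad(0\le j\le n).\tag{18}$$
Put $d=\tau\rho$. Split the kernel in (12) as $\Gamma=\Gamma_1+\Gamma_2$, with $\Gamma_1=\Gamma\varphi(\cdot/d)$. Both pieces satisfy $[\Gamma_i]_n\le CL$.

For $\Gamma_1$, the local form of Lemma 3 involves only $\Omega_{R+C}$. By (18), on $\Omega_R$,
$$|\partial_a^j[(\Gamma_1*u_x)\circ X]|\le C_RL\,\tau^{-1-j\theta}.$$
Since $\Gamma_2$ vanishes on $[-d,d]$, we have $\|\partial_x^i(\Gamma_2*u_x)\|_\infty\le CL\tau^{-1}d^{-i}$ for $i\le n$. By (18), for $1\le l\le n$,
$$|\partial_a^lX|\le C_R\,\tau^{1-(l-1)\theta}\le C_R\,d\,\tau^{-l\theta}.$$
The chain rule therefore gives the same bound for $\Gamma_2$ as for $\Gamma_1$. Together with (12) and (18), this yields
$$|\partial_a^j(qJ)|\le C_RL\,\tau^{-j\theta}\quad\text{on }\Omega_R\qquad(0\le j\le n).\tag{19}$$
By (14), $|\partial_a^nJ|+\tau|\partial_a^nW|\le C_R(1+\tau^{3/2-n\theta})$. Since $n>p$, this proves $\mathrm H(\theta')$ for $\theta'=\max(\frac1p,\theta-\frac1{2n})$. After finitely many steps we reach $\mathrm H(1/p)$.

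Now (19) gives $|\partial_a^jZ_t|\le CL\tau^{1-j/p}$ on $\Omega_1$. This is integrable in time for all $j\le p+1$. Hence $\partial_a^{p+1}Z$ is bounded on $\Omega_1$, and there are constants $z_j$ with
$$\partial_a^jZ(t,0)=z_j+O(L\tau^{2-j/p})\qquad(j\le p).$$
Given a small $r\ne0$, choose $\tau=|r|^p$. By (17) and Taylor's formula,
$$J_*(r)=\sum_{j\le p}\frac{z_j}{j!}r^j+O(|r|^{p+1})+O(L|r|^{2p}).$$
The last error is $O(|r|^{p+1})$, and the hypothesis forces $z_j=0$ for $j<p$. ∎

**Proof of Theorem A(b).** By Lemma 6, the hypothesis of Lemma 7 holds for $p=2$. If $c_p\ne0$, then $p$ is even and $c_p>0$, because $J_*\ge0$. The type is then $p/2$. If $c_p=0$, apply the lemma with $p+1$. If this process never stops, the type is $\infty$. ∎

**Proof of Theorem A(c).** Put $r=a-a_*$ and $w=-W(T,a_*)>0$, and let $J_*\sim c_*r^{2k}$. We first show
$$W(t,a)=-w+O(|r|+\tau L).\tag{20}$$
In the region $|r|\le\sqrt\tau$ we have $J\le C\tau$. There (13) gives $|W_t|\le CL$ and $|W_{at}|\le CL\tau^{-1/2}$. So $W_a$ is bounded in that region, and (20) holds there.

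For $\tau\le r^2$ we have $J\le Cr^2$. By (8) and Lemma 5,
$$|W_t|\le C\min(Lr^2\tau^{-1},\tau^{-3/4})\le C|r|L^{1/2}\tau^{-7/8}.$$
Integrating from the time at which $\tau=r^2$ completes the proof of (20).

Let $\eta$ denote any quantity that tends to zero as $(\tau,r)\to0$, and that is $O(|r|+\tau L)$ when $s>2k+\frac52$. By (20), the definition of type, and Lemma 7 for the rate,
$$J=J_*-\int_t^TW\,dt'=(c_*r^{2k}+w\tau)(1+\eta).$$
Set $\nu=c_*/((2k+1)w^{2k+1})$ and $F(z)=\tau z+\nu z^{2k+1}$. Integrating $J$ and $W$ in $a$, and using $u_x=W/J$, we get
$$y=F(wr)(1+\eta),\qquad u-\bar u=-wr(1+\eta),\qquad u_x=-\frac{1+\eta}{F'(wr)}.$$
On the other hand, $y=F(-B)$ and $B_y=-1/F'(B)$. Since $F$ is odd and $zF'(z)/F(z)\ge1$, it follows that $B=-wr(1+\eta)$. This proves (3).

Finally, $X(T,\cdot)$ is strictly increasing near $a_*$, so $r\to0$ as $(t,x)\to(T,\bar x(T))$. Also $|r|\le C|y|^{1/(2k+1)}$, which gives (4). ∎

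**Proof of Theorem A(d).** Points of finite type are isolated in the compact set $S$. So if all types are finite, $S$ is finite. If the largest type is $k$, then (17) gives $J\ge c\min(1,\operatorname{dist}(a,S))^{2k}$. Hence, for $a<b$,
$$X(t,b)-X(t,a)\ge c\min(1,b-a)^{2k+1},\qquad|U(t,b)-U(t,a)|\le C\min(1,b-a).$$
This is the Hölder bound.

Conversely, suppose $J_*(a_*+r)=O(|r|^p)$. At time $T$, the increment of $X$ between $a_*$ and $a_*+r$ is $O(|r|^{p+1})$, while that of $U$ is comparable to $|r|$. So $u(t)$ is unbounded in $C^\gamma$ for every $\gamma>1/(p+1)$. ∎

**Remark.** Every finite type occurs for the generalized Fornberg–Whitham and Burgers–Hilbert equations. Take the $H^{2k+3}$ solution of [OP] recalled in Section 1.1. Its Hölder bound excludes $J_*=O(|r|^{2k+1})$ at any point. By Lemma 7 all types are at most $k$, and by (d) one of them equals $k$.

## 6. Density

Since $\mathcal B^s$ is open and $H^\infty$ is dense in $H^s$, it remains to prove the last assertion of Theorem B. Fix $u_0\in\mathcal B^s\cap H^\infty$, and take $\mathcal U$ from Proposition 2 with $s=6$. A superscript $0$ refers to this solution.

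### Step 1. The curve of data

At a point where $\tau v=-\theta$ with $\theta\in\{\frac14,\frac12\}$, equations (6) and (8) give
$$(\tau v)_t=\frac{\theta(1-\theta)}\tau+O(L).$$
Fix a small $\delta_1>0$ such that, for $\tau\le2\delta_1$, this is positive and $M\asymp1/\tau$. In that time range we then have the following property:
$$\text{if }\tau v\le-\theta\text{ at }(t,a),\text{ then the same holds at }(t',a)\text{ for }t'\le t.\tag{21}$$
Since $v^0(T^0-\delta_1,a)\to0$ as $|a|\to\infty$, there is a compact interval $Q$ containing every label at which $\tau v^0\le-\frac14$ for some $\tau\le\delta_1$. Fix $0\le\chi\in C_c^\infty$ with $\chi=1$ near $Q$.

Let $0<\delta\le\delta_1$ and $t_0=T^0-\delta$. **Until $\delta$ is fixed in Step 3, all constants are independent of $\delta$.** Put $g(a)=\chi(a)(a-\bar a)$, with $\bar a$ chosen so that
$$\int g\,(v^0)^2J^0\,da=0\qquad\text{at }t=t_0.$$
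The number $\bar a$ is a weighted mean over $\operatorname{supp}\chi$, so each derivative of $g$ is bounded independently of $\delta$. Because the integral vanishes, we can define $\phi\in C_c^\infty$ by
$$\phi'(X^0(t_0,a))=g(a)\,v^0(t_0,a)^2.$$
Let $u^\lambda$ be the solution with $u^\lambda(t_0)=u^0(t_0)+\lambda\phi$. For $|\lambda|<\lambda_0(\delta)$ it extends back to time 0. Its data $u_0^\lambda$ form a smooth curve in $H^\infty\cap\mathcal U$, and its lifespan satisfies $\frac23\delta\le T(\lambda)-t_0\le\frac32\delta$. We will decrease $\lambda_0(\delta)$ when needed.

We label the flow of $u^\lambda$ by requiring $X(t_0,a,\lambda)=X^0(t_0,a)$. This differs from the labelling at time 0 by a diffeomorphism, whose difference from the identity tends to zero in $C^3_b$ as $\lambda\to0$. So for small $\lambda_0(\delta)$, estimates (10) and (17) and Lemmas 4 and 5 remain valid with constants independent of $\delta$. The number and types of the singular points are unchanged.

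### Step 2. Derivatives in $\lambda$

We claim that on $[t_0,T(\lambda))$, for $|\beta|\le2$,
$$|\partial^\beta v|\le C\tau^{-1-\omega},\qquad|\partial^\beta q|\le CL\tau^{-1-\omega},\qquad\omega=\omega(\beta):=\tfrac12\beta_1+\beta_2.\tag{22}$$

We first check that (12) extends to these derivatives. By Section 2, $\|\phi\|_{H^3}\le C\delta^{-C}\le C\tau^{-C}$. The functions $f=\partial_\lambda u$ and $f=\partial_\lambda^2u$ solve
$$f_t+(uf)_x=Kf+F,$$
with $F=0$ and $F=-((\partial_\lambda u)^2)_x$ respectively. Their data at $t_0$ are $\phi$ and $0$. The Leibniz rule and integration by parts give
$$\tfrac d{dt}\|\partial_x^nf\|_2\le CN\|\partial_x^nf\|_2+C\|u\|_{H^{n+2}}\|f\|_{H^{n-1}}+\|F\|_{H^n},$$
where the middle term is absent for $n=0$.

Since $N\le C/\tau$, induction on $n$ shows that $\|\partial_\lambda u\|_{H^3}$ and $\|\partial_\lambda^2u\|_{H^2}$ are tempered. Differentiating the flow equation shows that $\partial^\beta X$ is tempered for $1\le|\beta|\le2$. Thus Lemma 1 gives (12) with $|\partial^\beta q_1|\le C$ for all $|\beta|\le2$. Here $\epsilon$ is chosen at the given $(t,\lambda)$ and held fixed while differentiating. Consequently (13) and (15) hold for these $\beta$.

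At time $t_0$ we have $J=J^0$ and $W=J^0\big(v^0+\lambda g(v^0)^2\big)$. By Lemma 4 and (13),
$$E_\lambda(t_0)\le C\delta^{-1},\qquad E_{a\lambda}(t_0)\le C\delta^{-3/2},\qquad E_{\lambda\lambda}(t_0)=1.$$
Moreover,
$$\Pi_\lambda=E_\lambda,\qquad\Pi_{a\lambda}=E_{a\lambda}+2E_aE_\lambda,\qquad\Pi_{\lambda\lambda}=E_{\lambda\lambda}+E_\lambda^2.$$
Applying Gronwall's lemma to (15) in this order gives
$$\tau E_\lambda\le C,\qquad\tau E_{a\lambda}\le C\delta^{-1/2},\qquad\tau E_{\lambda\lambda}\le CL^2.$$
As $\tau\le2\delta$, we obtain $\Pi_\beta\le C\tau^{-\omega(\beta)}$ for $|\beta|\le2$. Now (22) follows from (13).

We deduce that **$T(\lambda)$ is Lipschitz**. Let $\lambda_1<\lambda_2$, and let $\mu$ minimize $T$ on $[\lambda_1,\lambda_2]$. By (22), $|\partial_\lambda v|\le CM^2$. So for $t_0\le t<T(\mu)$, the function $1/M(t,\cdot)$ is $C$-Lipschitz on this interval. Since $1/M\asymp\tau$,
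$$T(\lambda_i)-t\le C(T(\mu)-t)+C(\lambda_2-\lambda_1).$$
Letting $t\uparrow T(\mu)$ proves the assertion.

### Step 3. A monotonicity property

Where $v<0$, define the predicted breaking time
$$\Theta=t-\frac1v.$$
By (6), $\Theta_t=q/v^2$. Hence (22) gives
$$|\partial^\beta\Theta_t|\le CL\,\tau^{1-\omega(\beta)}\qquad\text{where }\tau v\le-\tfrac14,\quad|\beta|\le2.\tag{23}$$
Call $(t,a,\lambda)$ *steep* if $t\ge t_0$ and $\tau v\le-\frac12$. By (21), a steep label was steep at all times in $[t_0,t]$.

**Lemma 8.** *Choose $\delta$, and then $\lambda_0$, small enough. If $a<b$ are both steep at $(t,\lambda)$, then*
$$\partial_\lambda\Theta(t,b,\lambda)-\partial_\lambda\Theta(t,a,\lambda)\ge\tfrac12(b-a).$$

*Proof.* Both labels are steep at $t_0$, so $v\le-1/(3\delta)$ there. For small $\lambda_0$ this implies $\delta v^0\le-\frac14$, and hence $a,b\in Q$. At these labels
$$\partial_\lambda\Theta(t_0)=\frac g{(1+\lambda gv^0)^2}.$$
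For small $\lambda_0$, the right side has $a$-derivative at least $\frac34$ on all of $Q$. So the difference at time $t_0$ is at least $\frac34(b-a)$.

We claim that at each time in $[t_0,t]$,
$$|\partial_\lambda\Theta_t(b)-\partial_\lambda\Theta_t(a)|\le CL\tau^{-1/2}(b-a).$$
Suppose first that $b-a\le c\sqrt\tau$, with $c$ small. Since $|v_a|\le C\tau^{-3/2}$, we have $\tau v\le-\frac14$ on $[a,b]$, and (23) applies with $\beta=(1,1)$. If instead $b-a>c\sqrt\tau$, apply (23) with $\beta=(0,1)$ at each endpoint. This proves the claim.

It remains to choose $\delta$ so that $C\int_0^{2\delta}L\tau^{-1/2}\,d\tau\le\frac14$. ∎

We now fix $\delta$ and $\lambda_0$, and allow constants to depend on them. Integrating (23) from $t_0$ gives
$$|\partial_\lambda^2\Theta|\le CL^2\qquad\text{at steep points}.\tag{24}$$

### Step 4. An upper bound for the lifespan

Fix $\lambda\in(-\lambda_0,\lambda_0)$. In this step and the next, $J_*$ and $S$ belong to $u^\lambda$. Since $\tau v+1=Z/J$, (17) gives
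$$|\tau v+1|\le C\big(J_*/\tau+\tau L\big).\tag{25}$$
So each $a\in S$ is steep for $t$ near $T(\lambda)$. By (23) there is a number $\ell(a)$ such that
$$\partial_\lambda\Theta(t,a,\lambda)=\ell(a)+O(\tau L).\tag{26}$$

**Lemma 9.** *Let $\Lambda_1$ be a sufficiently large constant, and put $t_h=T(\lambda)-\Lambda_1|h|$. Let $b=b(h)$ be labels with $J_*(b)=o(|h|)$. For all small $h\ne0$, the point $(t_h,b,\lambda)$ is steep, and*
$$T(\lambda+h)\le T(\lambda)+h\,\partial_\lambda\Theta(t_h,b,\lambda)+CJ_*(b)+Ch^2\log^2|h|.$$

*Proof.* By (25), $\tau v=-1+o(1)$ at $(t_h,b,\lambda)$. Let $\mu$ lie between $\lambda$ and $\lambda+h$. Since $T$ is Lipschitz,
$$T(\mu)-t_h=\Lambda_1|h|\,\big(1+O(1/\Lambda_1)\big).$$
By (22), $|v(t_h,b,\mu)-v(t_h,b,\lambda)|\le C/(\Lambda_1^2|h|)$. Hence $\tau v=-1+o(1)+O(1/\Lambda_1)$ at $(t_h,b,\mu)$. For large $\Lambda_1$ and small $h$, all these points are steep.

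By (8), $\tau\le1/M+C\tau^2L$, and $1/M\le-1/v$ wherever $v<0$. Therefore
$$T(\lambda+h)\le\Theta(t_h,b,\lambda+h)+Ch^2\big|\log|h|\big|.$$
Expand $\Theta$ to first order in the parameter, using (24) for the remainder. Finally, $\Theta-T=-(\tau v+1)/v$, so (25) gives
$$\Theta(t_h,b,\lambda)\le T(\lambda)+CJ_*(b)+Ch^2\big|\log|h|\big|.$$
This proves the lemma. ∎

### Step 5. Exceptional parameters

Suppose $u_0^\lambda\notin\mathcal G^s$. We show that there are $\ell\in\mathbb R$ and $c>0$ such that
$$T(\lambda+h)\le T(\lambda)+\ell h-c|h|^{4/3}\qquad\text{for all small }h.\tag{27}$$

*Case 1: $S$ contains two points $a_1<a_2$.* Lemma 8 gives $\ell(a_2)-\ell(a_1)\ge\frac12(a_2-a_1)$. Let $\ell$ be the average of $\ell(a_1)$ and $\ell(a_2)$. Apply Lemma 9 with $b=a_1$ for $h>0$, and with $b=a_2$ for $h<0$. By (26),
$$T(\lambda+h)\le T(\lambda)+\ell h-\tfrac14(a_2-a_1)|h|+Ch^2\log^2|h|.$$
This implies (27).

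*Case 2: some $a\in S$ is not of type 1.* By Theorem A(b), $J_*(a+r)=O(r^4)$. Apply Lemma 9 with $b=a-\eta h^{1/3}$, where $\eta>0$ and $h^{1/3}$ is the real cube root. Both $a$ and $b$ are steep at $(t_h,\lambda)$. Lemma 8 and (26) give
$$T(\lambda+h)\le T(\lambda)+\ell(a)h-\big(\tfrac12\eta-C\eta^4\big)|h|^{4/3}+Ch^2\log^2|h|.$$
For small $\eta$ this implies (27).

### Step 6. The dimension bound

Let $\mathcal E_n$ be the set of $\lambda$ for which there is $\ell_\lambda$ such that (27) holds with $c=1/n$ for all $|h|\le1/n$. By Step 5, every exceptional parameter lies in some $\mathcal E_n$.

Let $\lambda,\mu\in\mathcal E_n$ with $|\lambda-\mu|\le1/n$. Adding their two inequalities gives
$$\tfrac2n|\mu-\lambda|^{4/3}\le(\ell_\lambda-\ell_\mu)(\mu-\lambda),$$
and hence
$$|\mu-\lambda|\le(n/2)^3|\ell_\lambda-\ell_\mu|^3.$$
So the part of $\mathcal E_n$ in any interval of length $1/n$ is the image of a subset of $\mathbb R$ under a map $\ell_\lambda\mapsto\lambda$ that satisfies a Hölder condition of exponent 3. Such an image has Hausdorff dimension at most $1/3$, and so does a countable union of such images.

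In particular, $u_0^\lambda\in\mathcal G^s$ for almost every $\lambda$, and $u_0$ is a limit of elements of $\mathcal G^s$. This completes the proof of Theorem B. ∎
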